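# The sharp mass threshold and stable blow-up for the modified Novikov–Veselov equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Taimanov found a solution of the modified Novikov–Veselov equation that has mass $3\pi$, decays like $|z|^{-2}$, and is singular at one point of space-time. We construct solutions with such a one-point singularity that decay faster than any power and have any prescribed mass greater than $\pi$. This range is optimal: Schwartz data of mass at most $\pi$ give global solutions. We also prove a spectral criterion for blow-up. It applies to an open set of data, which contains Gaussians and compactly supported functions of every mass greater than $\pi$. The first two results also hold for the focusing Davey–Stewartson II equation.

## 1. Introduction

The modified Novikov–Veselov (mNV) equation [4] for a real function $U(z,t)$, $z=x+iy$, is

$$
U_t=\Big(U_{zzz}+3U_zV+\tfrac32UV_z\Big)+\Big(U_{\bar z\bar z\bar z}+3U_{\bar z}\bar V+\tfrac32U\bar V_{\bar z}\Big),\qquad V_{\bar z}=(U^2)_z, \tag{1}
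$$

with $V\to0$ at infinity. The mass $M(U)=\int|U|^2\,dx\,dy$ is conserved and scale invariant. Let $\mathcal S$ be the Schwartz space on $\mathbb C$. A *Schwartz solution* is a solution that is $C^1$ in $t$ with values in $\mathcal S$. It is determined by its initial value (Lemma 9).

### Known results

Taimanov [17, 18] constructed a rational solution of (1) that decays like $|z|^{-2}$ and is real-analytic except at one point of $\mathbb R^3$. Its mass is $3\pi$ at regular times and $2\pi$ at the singular time. His method, the Moutard transformation, gives further explicit examples and also applies to the focusing Davey–Stewartson II (DS II) equation; see [19]. The examples exhibited there are rational, with masses in $\pi\mathbb Z$.

Perturbative arguments give local well-posedness in $H^s$, $s>1$ (Angelopoulos [1]), and global well-posedness for sufficiently small $L^2$ data (Schottdorf [14]; see also [9]). Nachman, Perry and Tataru [9] proved global well-posedness for all $L^2$ data for the *defocusing* mNV system. Equation (1) has the focusing sign.

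For focusing DS II, Sung [16] proved global existence under a smallness condition, and Ozawa [10] found an explicit blow-up solution with $|z|^{-2}$ decay. Lakshtanov and Vainberg [8] developed inverse scattering for large data, allowing singular solutions. Blow-up has also been studied numerically [7].

To my knowledge, the sharp threshold, blow-up from Schwartz data, and stable blow-up have not previously been established for (1).

### New results

**Theorem 1 (one-point singularities).** *For every $m>\pi$ there is a solution $(U,V)$ of (1), real-analytic on $(\mathbb C\times\mathbb R)\setminus\{(0,0)\}$, with the following properties.*

1. *$U$ is a Schwartz solution for $t<0$ and for $t>0$. The function $U(\cdot,0)$ and all its derivatives also decay faster than any power of $|z|$. For every $t$, $V=O(|z|^{-2})$.*
2. *The mass is $m$ for $t\ne0$ and $m-\pi$ for $t=0$.*
3. *$U(\cdot,t)^2\rightharpoonup U(\cdot,0)^2+\pi\delta_0$ as measures when $t\to0$.*

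**Theorem 2 (sharpness).** *Every real $U_0\in\mathcal S$ with $M(U_0)\le\pi$ is the initial value of a Schwartz solution defined for all $t\in\mathbb R$. Moreover $\|U(t)\|_\infty\to0$ as $|t|\to\infty$.*

To state the blow-up criterion, let $e_k(z)=e^{kz-\bar k\bar z}$. For $q\in\mathcal S$ and $k\in\mathbb C$ consider the Dirac system

$$
\bar\partial a=pb,\qquad \partial b=-\bar p a,\qquad p=q\bar e_k. \tag{2}
$$

The *exceptional set* $E(q)$ consists of those $k$ for which (2) has a nonzero solution tending to $0$ at infinity. We call $q$ *regular* if $E(q)=\emptyset$, and write $\mathcal R$ for the set of regular $q\in\mathcal S$.

For real $U$ with $0\notin E(U)$, the integer $\operatorname{ind}U$ is the spectral flow of the Dirac operators with potentials $\lambda U$, $0\le\lambda\le1$; see Section 6. For $W\ge0$, let $B_W$ be the operator on $L^2(\mathbb C)$ with kernel

$$
\frac{W(z)^{1/2}\,W(w)^{1/2}}{\pi(z-w)}.
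$$

**Theorem 3 (stable blow-up).** *The set $\mathcal O$ of real regular $U_0$ with $\operatorname{ind}U_0\neq0$ is open in the real Schwartz space. For $U_0\in\mathcal O$, the maximal Schwartz solution exists on a bounded interval $(t_-,t_+)$. At each endpoint there are points $z_1,\dots,z_n$, $n\ge1$, outside which $U(t)$ converges locally smoothly to a function $U_*$, and*

$$
U(t)^2\rightharpoonup U_*^2+\sum_{j=1}^n\nu_j\delta_{z_j},\qquad \nu_j\ge\pi .
$$

*Furthermore:*

1. *Let $0\le W\in\mathcal S$ and $\lambda\|B_W\|>1$, where $1/\lambda$ is not a singular value of $B_W$. If $W$ is radial, or if $M(\lambda W)<2\pi$, then $\lambda W\in\mathcal O$.*
2. *For every $m>\pi$, the set $\mathcal O$ contains a function in $C_c^\infty$ of mass $m$. If $m<2\pi$, it also contains all real Schwartz functions in an $L^2$ ball around that function.*

For example, the solution with initial value $\lambda e^{-|z|^2}$ is global for $0\le\lambda\le\sqrt2$. It blows up in both time directions for all $\lambda\ge1.48$ outside a discrete set.

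We use the $\bar\partial$-scattering method [3, 16], which Perry [11] applied to defocusing mNV. Perry [12] also described the exceptional set by a renormalized determinant and derived a $\bar\partial$-equation for it. We prove the facts of this kind that we need. Our main tool is a trace formula in which each exceptional point carries mass at least $\pi$. The constant $\pi$ is familiar from the inequalities of Willmore and Bär [2, 5].

## 2. The scattering transform

Integrals are taken with respect to area. Put

$$
I(f)=\frac1\pi\int f,\qquad Cf=\frac1{\pi z}*f,\qquad \bar Cf=\frac1{\pi\bar z}*f,\qquad \mathcal Fq(k)=I(e_k\bar q).
$$

Thus $\bar\partial C=\partial\bar C=1$, and $\mathcal F$ preserves the $L^2$ norm. For $f\in\mathcal S$ we have the expansion

$$
Cf(z)\sim\sum_{j\ge1}z^{-j}I(w^{j-1}f(w))\qquad(z\to\infty), \tag{3}
$$

with remainders controlled by Schwartz seminorms of $f$. We write

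$$
f^t=e^{-t\Omega}f,\qquad \Omega(w)=w^3-\bar w^3 .
$$

Note that $|f^t|=|f|$. Let $X^n=(1+|z|^2)H^n(\mathbb C)$ and $X=X^0$. The space $X$ contains $L^\infty$ and $L^4$. Define

$$
T=T_{q,k}=C\,p\,\bar C\,\bar p=C\,q\,R_k\,\bar q,
$$

where $R_k=\bar e_k\bar Ce_k=(\partial+k)^{-1}$ is convolution with $\bar e_k(z)/(\pi\bar z)$.

**Lemma 1.**

(a) *$T_{q,k}$ is Hilbert–Schmidt on $X$. In that norm it is smooth in $(q,k)$, and continuous in $q\in\mathcal S$ uniformly in $k$.*

(b) *$\|T_{q,k}\|_{HS}\to0$ as $k\to\infty$.*

(c) *$\sup_k\|T_{q^t,k}\|_{HS}\to0$ and $\|\mathcal Fq^t\|_\infty\to0$ as $|t|\to\infty$.*

(d) *$T_{q,k}$ and each of its $k$-derivatives are bounded from $X^n$ to $X^{n+1}$, uniformly for $k\in\mathbb C$ and $q$ in bounded subsets of $\mathcal S$.*

*Proof.* The kernel of $T$ is

$$
\frac{\bar p(w)}{\pi^2}\int\frac{p(\zeta)}{(z-\zeta)(\bar\zeta-\bar w)} .
$$

Its modulus is at most a Schwartz seminorm of $q$ times $|q(w)|(1+\log^+|z-w|^{-1})$. This bound is square integrable against $(1+|z|^2)^{-2}(1+|w|^2)^2$. Since $T$ is bilinear in $(p,\bar p)$, (a) follows. Part (b) follows from the Riemann–Lebesgue lemma for $z\neq w$ and dominated convergence.

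For every $f\in L^1$ we have $\sup_k|\int f^t\bar e_k|\to0$ as $|t|\to\infty$. For indicators of rectangles this is van der Corput's lemma in $y$, since the third $y$-derivative of the phase has modulus $12|t|$. The general case follows by density. Dominated convergence now gives (c).

For (d), a $k$-derivative of $R_k$ of order $j\geq 0$ is convolution with a kernel that is $O(|z|^{j-1})$ uniformly in $k$. It commutes with $z$-derivatives, and the factors $q,\bar q$ absorb all polynomial weights. Finally, $C$ maps $(1+|z|^2)^{-1}H^n$ to $X^{n+1}$, because its kernel lies in $L^1+L^\infty$ and $\nabla C$ is bounded on $L^2$. ∎

By Liouville's theorem and (d), the solutions of (2) vanishing at infinity correspond to the elements $a\in\ker(1+T)$, with $b=-\bar C(\bar pa)$. So $k\in E(q)$ if and only if $1+T$ is not invertible. If $(a,b)\neq0$ solves (2), then $(-\bar b,\bar a)$ is a linearly independent solution. Hence

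$$
\dim\ker(1+T_{q,k})\ge2\qquad\text{for }k\in E(q). \tag{4}
$$

For $k\notin E(q)$, the system (2) has a unique *normalized solution*, that is, one tending to $(1,0)$ at infinity. It is $a=(1+T)^{-1}1$, $b=-\bar C(\bar pa)$. The *scattering transform* of $q$ is

$$
s(k)=\Phi q(k)=I(e_k\bar qa).
$$

By (3), $b=-s/\bar z+O(|z|^{-2})$. In terms of $d=\bar e_kb=-R_k(\bar qa)$, the system (2) reads

$$
\bar\partial a=qd,\qquad(\partial+k)d=-\bar qa. \tag{5}
$$

**Lemma 2.** *$E(q)$ is compact and $\mathcal R$ is open. Suppose $q$ depends smoothly on finitely many real parameters. Off the exceptional set, $a\in X^n$ and $s$ are smooth in $k$ and the parameters. As $k\to\infty$, each derivative of $a$ is bounded in $X^n$ and each derivative of $s$ decays rapidly, locally uniformly in the parameters. In particular, $\Phi$ maps smooth families in $\mathcal R$ to smooth families in $\mathcal S$. Finally, for fixed $z$,*

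$$
a\to1,\qquad kd\to-\bar q(z)\qquad(k\to\infty). \tag{6}
$$

*Proof.* The first sentence follows from Lemma 1(a),(b). These also bound $(1+T)^{-1}$ on $X$ for large $k$. The identity $(1+T)^{-1}=1-T(1+T)^{-1}$ and Lemma 1(d) transfer bounds from $X$ to every $X^n$. Differentiating $(1+T)a=1$ gives the claims about $a$.

Each derivative of $s$ has the form $I(e_kF_k)$, with $F_k$ bounded in $\mathcal S$ for large $k$. Integration by parts gives rapid decay.

By Lemma 1(b) and interpolation, $a\to1$ in every $X^n$, so $f=\bar qa\to\bar q$ in $\mathcal S$. Now (6) follows from $kR_kf=f-k^{-1}(\partial f-R_k\partial^2f)$, since $R_k:\mathcal S\to L^\infty$ is bounded uniformly in $k$. ∎

**Lemma 3.** *For $k\notin E(q)$,*

$$
\partial_{\bar k}a=s\bar e_k\bar d,\qquad \partial_{\bar k}d=-s\bar e_k\bar a. \tag{7}
$$

*Thus $(a,\bar d)$, as a function of $k$, solves (2) with potential $s$ and spectral parameter $z$.*

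*Proof.* Differentiating the kernel gives $(\partial_{\bar k}R_k)f=\bar e_kI(e_kf)$. Also $-\bar b=C(p\bar a)$ and $\bar a=1+\bar C(\bar p\bar b)$. Therefore

$$
(\partial_{\bar k}T)f=I(\bar pf)\,Cp,\qquad (1+T)^{-1}Cp=-\bar b. \tag{8}
$$

It follows that $\partial_{\bar k}a=s\bar b=s\bar e_k\bar d$. Then $\partial_{\bar k}d=-s\bar e_k-s\bar e_k\bar C(\bar p\bar b)=-s\bar e_k\bar a$. ∎

**Lemma 4.** *We have $E(\bar q)=-E(q)$, and $\Phi\bar q(-k)=\overline{\Phi q(k)}$ for $k\notin E(q)$. If $q$ is radial, then $E(q)$ is rotation invariant.*

*Proof.* Replacing $(q,k)$ by $(\bar q,-k)$ replaces $p$ by $\bar p$. If $1+T$ is not invertible, its transpose $1+\bar p\bar CpC$ has a null vector $g\ne0$ in $(1+|z|^2)^{-1}L^2$. Then $Cg\in X$ is a nonzero null vector of $1+C\bar p\bar Cp$. By symmetry, $E(\bar q)=-E(q)$.

Let $(\alpha,\beta)$ be the normalized solution for $\bar p$. The equations give $\partial(b\bar\alpha)=\bar\partial(a\bar\beta)$. Integrate over large discs, using $b\sim-\Phi q(k)/\bar z$ and $\beta\sim-\Phi\bar q(-k)/\bar z$. This gives the second claim.

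If $q$ is radial and $|\zeta|=1$, then $(a(\zeta z),\bar\zeta b(\zeta z))$ solves (2) at $\zeta k$ whenever $(a,b)$ solves it at $k$. ∎

## 3. A trace formula

We use the regularized determinant $\det_2$ [15, Chapter 9]. The function $\det_2(1+T)$ is entire on Hilbert–Schmidt operators, equals $1$ at $T=0$, and vanishes exactly when $1+T$ is not invertible. It depends only on the nonzero eigenvalues of $T$, counted with algebraic multiplicity. It satisfies

$$
\delta\log\det\nolimits_2(1+T)=\operatorname{tr}\big[((1+T)^{-1}-1)\,\delta T\big],
$$

$$
\det\nolimits_2\big((1+T_1)(1+T_2)\big)=\det\nolimits_2(1+T_1)\det\nolimits_2(1+T_2)\,e^{-\operatorname{tr}T_1T_2}.
$$

We first describe the determinant near a zero. Let $T(k)$ be a smooth Hilbert–Schmidt family, and let $\Pi$ be the orthogonal projection onto $N=\ker(1+T(k_0))$. Choose an operator $Z=Z\Pi$ mapping $N$ onto a complement of the range of $1+T(k_0)$. Then $G(k)=1+T(k)+Z$ is invertible near $k_0$. Set

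$$
L(k)=\big(1-\Pi G(k)^{-1}Z\big)\big|_N . \tag{9}
$$

This matrix is smooth and $L(k_0)=0$. In the factorization $1+T=G(1-G^{-1}Z)$, the second factor is block triangular with diagonal blocks $L$ and $1$. So near $k_0$,

$$
|\det\nolimits_2(1+T)|\asymp|\det L|,\qquad\|(1+T)^{-1}\|\lesssim1+\frac{\|L\|^{\dim N-1}}{|\det L|}. \tag{10}
$$

Put $\tau(k)=\tau_q(k)=\det_2(1+T_{q,k})$. By (4) and (10), near any $k_0\in E(q)$,

$$
|\tau(k)|\lesssim|k-k_0|^2,\qquad\|(1+T_{q,k})^{-1}\|\lesssim\frac{|k-k_0|}{|\tau(k)|}. \tag{11}
$$

**Proposition 5.** *For every $q\in\mathcal S$, the set $E(q)$ is finite, and in the sense of distributions*

$$
\mu_q:=\partial_k\partial_{\bar k}\log|\tau_q|+|\mathcal Fq|^2=|\Phi q|^2+\sum_{\kappa\in E(q)}\nu_\kappa\delta_\kappa,\qquad\nu_\kappa\ge\pi. \tag{12}
$$

*Near $\kappa\in E(q)$ we have $|\tau_q(k)|\asymp|k-\kappa|^{2\nu_\kappa/\pi}$. Moreover*

$$
M(q)=M(\Phi q)+\sum_{\kappa\in E(q)}\nu_\kappa. \tag{13}
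$$

*Proof.* Off $E(q)$, formula (8) gives

$$
\partial_{\bar k}\log\tau=-I(\bar q\bar d)-I(\bar p\,Cp).
$$

By (7), $\partial_k\bar d=-\bar se_ka$, so the $k$-derivative of the first term on the right is $|s|^2$. Also

$$
\partial_kI(\bar p\,Cp)=\partial_k\,\frac1{\pi^2}\iint\frac{\bar q(z)q(w)e_k(z-w)}{z-w}=|\mathcal Fq|^2 .
$$

Taking real parts, we get $\partial_k\partial_{\bar k}\log|\tau|=|s|^2-|\mathcal Fq|^2$ off $E(q)$.

Choose a smooth real $h$ with $\partial_k\partial_{\bar k}h=|\mathcal Fq|^2$. The function $\log|\tau|+h$ is upper semicontinuous, is subharmonic off the compact set $E(q)$, and equals $-\infty$ on $E(q)$. It satisfies the local sub-mean inequality everywhere, so it is subharmonic on $\mathbb C$. Hence $\mu_q$ is a locally finite positive measure.

Let $\ell(r)$ be the mean of $\log|\tau|$ over $|k-\kappa|=r$, where $\kappa\in E(q)$. Jensen's formula and (11) give

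$$
\nu_\kappa:=\mu_q(\{\kappa\})=\frac\pi2\lim_{r\to0}\frac{\ell(r)}{\log r}\ge\pi .
$$

So $E(q)$ is finite and (12) holds. In the statement, the relation $|\tau_q|\asymp|k-\kappa|^{2\nu_\kappa/\pi}$ is meant only in this sense of logarithmic circle means; everywhere else $\asymp$ denotes two-sided pointwise bounds. In particular, a pointwise bound $|\tau|\asymp|k-\kappa|^2$ implies $\nu_\kappa=\pi$.

Now let $\ell(r)$ be the mean of $\log|\tau|$ over $|k|=r$. For large $r$,

$$
r\ell'(r)=\frac2\pi\Big(\mu_q(\{|k|<r\})-\int_{|k|<r}|\mathcal Fq|^2\Big).
$$

The right side has a limit as $r\to\infty$. By Lemma 1(b), $\ell(r)\to0$, so that limit is zero. Thus $\mu_q(\mathbb C)=M(q)$, which is (13). ∎

**Corollary 6.** *$\Phi$ maps $\mathcal R$ to itself, preserves mass, and satisfies $\Phi\Phi q=q$. A potential $q\in\mathcal R$ is real if and only if $s=\Phi q$ satisfies*

$$
s(-k)=\overline{s(k)}. \tag{14}
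$$

*Proof.* Let $q\in\mathcal R$. Then $s\in\mathcal S$ and $M(s)=M(q)$. For $z\notin E(s)$, (6) and (7) show that $(a,\bar d)$ is the normalized solution for the potential $s$. Therefore $\Phi s(z)=-\lim_{k\to\infty}\bar k\bar d=q(z)$ off the finite set $E(s)$.

Applying (13) to $s$ gives $M(q)\ge M(q)+\pi\,\#E(s)$, so $s$ is regular. The last assertion follows from Lemma 4 and the injectivity of $\Phi$ on $\mathcal R$. ∎

**Proposition 7.** *If $q\in\mathcal S$ and $M(q)\le\pi$, then $q$ is regular.*

*Proof.* Suppose $k_0\in E(q)$. By Proposition 5, $M(q)=\pi$, $E(q)=\{k_0\}$, $s=0$ and $\mu_q=\pi\delta_{k_0}$. By Weyl's lemma, $\log|\tau|-2\log|k-k_0|$ is smooth. So (11) gives $\|(1+T)^{-1}\|\lesssim|k-k_0|^{-1}$ near $k_0$. By Lemma 1(d), $a$ and $d$ are $O(|k-k_0|^{-1})$ for each fixed $z$.

By (7), both functions are holomorphic in $k\ne k_0$. Together with (6), this forces

$$
a=1+\frac{\alpha(z)}{k-k_0},\qquad d=-\frac{\bar q(z)}{k-k_0},
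$$

where $\alpha$ is smooth and tends to $0$ at infinity. Substitution in (5) yields

$$
\bar\partial\alpha=-|q|^2,\qquad(\partial+k_0)\bar q=\alpha\bar q.
$$

Let $g=\pi^{-1}\log|z|^2*|q|^2$. Then $\partial g=C|q|^2=-\alpha$, so $\partial(e^ge_{k_0}\bar q)=0$. Since $e^g$ grows at most polynomially, this antiholomorphic function tends to zero at infinity. Hence $q=0$, a contradiction. ∎

## 4. The flow and the proof of Theorem 2

**Proposition 8.** *Let $s\in\mathcal S$ satisfy (14). On the open set of times for which $s^t\in\mathcal R$, the function $U(t)=\Phi(s^t)$ is a real Schwartz solution of (1) of mass $M(s)$.*

*Proof.* Each $s^t$ satisfies (14). By Lemma 2 and Corollary 6, $U(t)$ is a smooth family of real regular potentials of mass $M(s)$, and $\Phi U(t)=s^t$.

Let $a,d$ be the functions in (5) for $q=U(t)$. As a function of $k$, the pair $(a,\bar d)$ is the normalized solution for $s^t$. Lemma 2, applied to $s^t$, and (3) give expansions

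$$
a\sim1+\sum_{j\ge1}a_jk^{-j},\qquad d\sim\sum_{j\ge1}d_jk^{-j},
$$

which may be differentiated in $z,\bar z,t$. The coefficients

$$
a_j=I(k^{j-1}s^t\bar e_z\bar d) \tag{15}
$$

(with integration in $k$) are bounded functions of $z$. From (5),

$$
d_1=-U,\qquad d_{j+1}=-\partial d_j-Ua_j,\qquad\bar\partial a_j=Ud_j .
$$

In particular $a_1+C(U^2)$ is bounded and entire, hence constant in $z$. So $V=-\partial a_1$ is the function $V$ in (1). Also $d_2=U_z-Ua_1$, which shows that $a_2+\frac12\partial a_1-\frac12a_1^2$ is entire. It is bounded, and therefore

$$
\partial a_2+Va_1=\tfrac12V_z. \tag{16}
$$

Put $\theta=kz+k^3t$ and $\psi=e^\theta(a,d)$. Then (7) becomes

$$
\partial_{\bar k}\psi=s(k)\,(\bar\psi_2,-\bar\psi_1).
$$

This equation is preserved by $\partial_t$. It is also preserved by every $k$-independent differential operator in $z,\bar z$ of the form

$$
A=\begin{pmatrix}P&S\\-\bar S&\bar P\end{pmatrix},
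$$

where the bar conjugates the coefficients and interchanges $\partial$ and $\bar\partial$. We take the operator of the Manakov triple for (1) (see [18]):

$$
P=\partial^3+\bar\partial^3+3V\partial+\tfrac32V_z,\qquad S=-3U_{\bar z}\bar\partial+3U\bar V .
$$

Let $\chi=e^{-\theta}(\partial_t-A)\psi$. Then $(\chi_1,\bar\chi_2)$ solves (2) in the variable $k$, with potential $s^t$. Writing $\Lambda=\partial_t-\partial^3-\bar\partial^3-3k\partial^2-3k^2\partial$, we have

$$
\begin{aligned}
\chi_1&=\Lambda a-3V(\partial+k)a-\tfrac32V_za+3U_{\bar z}\bar\partial d-3U\bar Vd,\\
\chi_2&=\Lambda d-3\bar V\bar\partial d-\tfrac32\bar V_{\bar z}d-3U_z(\partial+k)a+3UVa .
\end{aligned}
$$

In $\chi_1$, the coefficients of $k$ and $k^0$ are

$$
-3\partial a_1-3V\qquad\text{and}\qquad-3\partial^2a_1-3\partial a_2-3Va_1-\tfrac32V_z .
$$

They vanish by $V=-\partial a_1$ and (16). In $\chi_2$, they are

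$$
-3\partial d_1-3U_z\qquad\text{and}\qquad-3\partial^2d_1-3\partial d_2-3U_za_1+3UV .
$$

They vanish by the formulas for $d_1$ and $d_2$. Thus $\chi\to0$ as $k\to\infty$. Since $s^t$ is regular, $\chi=0$.

Using $\partial d_2+d_3=-Ua_2$, the coefficient of $k^{-1}$ in $\chi_2$ now gives

$$
0=-U_t+U_{zzz}+U_{\bar z\bar z\bar z}+3\bar VU_{\bar z}+\tfrac32\bar V_{\bar z}U+3U_zV+3U(\partial a_2+Va_1).
$$

By (16), this is (1). ∎

**Lemma 9.** *Two Schwartz solutions with the same initial value coincide on their common interval of existence.*

*Proof.* For solutions $(U,V)$ and $(U',V')$, put $w=U-U'$ and $\sigma=U+U'$. Then $V-V'=\partial C(\sigma w)$, so $\|V-V'\|_2\lesssim\|w\|_2$ locally in time. We have

$$
w_t=(\partial^3+\bar\partial^3)w+2\operatorname{Re}\Big[3Vw_z+3U'_z(V-V')+\tfrac34w(V+V')_z+\tfrac34\sigma\,\partial^2C(\sigma w)\Big].
$$

Multiply by $w$ and integrate. The linear term and the last term contribute zero, because $\partial^3+\bar\partial^3$ and $\partial^2C$ have odd symbols. The other terms are $O(\|w\|_2^2)$, after integrating by parts in $\int Vww_z$. Gronwall's inequality gives $w=0$. ∎

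**Proof of Theorem 2.** By Proposition 7, $U_0$ is regular. Let $s=\Phi U_0$. Since $M(s^t)=M(U_0)\le\pi$, every $s^t$ is regular. Hence $U(t)=\Phi(s^t)$ is a global Schwartz solution with $U(0)=U_0$. By the definition of $\Phi$,

$$
|U(z,t)|\le|\mathcal Fs^t(z)|+c\,\big\|(1+T_{s^t,z})^{-1}1-1\big\|_X ,
$$

with $c$ independent of $z$ and $t$. By Lemma 1(c), the right side tends to zero uniformly in $z$. ∎

The next lemma describes what happens when regularity fails.

**Lemma 10.** *Let $s\in\mathcal S$, and let $t\to t_0$ through values for which $s^t$ is regular. Then $\Phi s^t\to\Phi s^{t_0}$ locally smoothly off $E(s^{t_0})$, and $|\Phi s^t|^2\rightharpoonup\mu_{s^{t_0}}$.*

*Proof.* The first claim is part of Lemma 2. Let $\phi\in C_c^\infty$ be constant near each point of the finite set $E(s^{t_0})$. Then

$$
\int\phi\,d\mu_{s^t}=\int\log|\tau_{s^t}|\,\partial\bar\partial\phi+\int\phi\,|\mathcal Fs^t|^2
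$$

is continuous at $t_0$. Such $\phi$ are uniformly dense in $C_0(\mathbb C)$, and all the measures have total mass $M(s)$. ∎

## 5. Proof of Theorem 1

We choose scattering data $W$ for which $z\in E(W^t)$ only when $(z,t)=(0,0)$.

For $0\le W\in L^2$ we have $B_W=W^{1/2}CW^{1/2}$. Since $C:L^{4/3}\to L^4$ is bounded, $B_W$ depends continuously in operator norm on $W\in L^2$. It is compact when $W$ is bounded with compact support, and hence always. Also $B_{\lambda W}=\lambda B_W$ and $B_W^*=-W^{1/2}\bar CW^{1/2}$.

Suppose that $0\le W\in\mathcal S$ and $p=Wu\in\mathcal S$ with $|u|=1$. Then $T=Cp\bar C\bar p$ is the product of the Hilbert–Schmidt operator $CWu\bar C\bar uW^{1/2}:L^2\to X$ and the bounded operator $W^{1/2}:X\to L^2$. Reversing the factors preserves the nonzero eigenvalues and their multiplicities, so

$$
\det\nolimits_2(1+T)=\det\nolimits_2(1-B_WuB_W^*\bar u). \tag{17}
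$$

**Lemma 11.** *For every $m>\pi$ there is a radial $W\in C_c^\infty$ with $W\ge0$, $M(W)=m$ and $\|B_W\|=1$.*

*Proof.* The ratio $M(W)/\|B_W\|^2$ is continuous and homogeneous of degree zero on the convex set of nonzero, nonnegative, radial functions in $C_c^\infty$. It suffices to show that its infimum is at most $\pi$ and that it is unbounded.

Let $Q=(1+|z|^2)^{-1}$. Then $M(Q)=\pi$ and $B_QQ^{3/2}=\bar zQ^{3/2}$. Since $\int Q^3=\int|z|^2Q^3$, we get $\|B_Q\|\ge1$. Radial cutoffs of $Q$ show that the infimum is at most $\pi$.

Next take $0\le W\le1$ supported in $1\le|z|\le1+\varepsilon$, with $M(W)\ge\varepsilon$. Schur's test gives $\|B_W\|\lesssim\varepsilon\log(1/\varepsilon)$, so the ratio is unbounded as $\varepsilon\to0$. ∎

Fix such a $W$ and regard it as a function of $k=re^{i\varphi}$. Put $B=B_W$ and $N=\ker(1-BB^*)$.

**Step 1: the space $N$.** For $j\ge1$ define operators on $L^2(r\,dr)$ by

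$$
(H_jh)(r)=2W(r)^{1/2}\int_0^r(\rho/r)^jW(\rho)^{1/2}h(\rho)\,d\rho .
$$

Expanding the Cauchy kernel in geometric series gives

$$
B(he^{i(1-j)\varphi})=(H_jh)e^{-ij\varphi},\qquad B(he^{ij\varphi})=-(H_j^*h)e^{i(j-1)\varphi}.
$$

Each $H_j$ is compact with nonnegative kernel, so its norm is attained at some $h\ge0$. For $j\ge2$, we have $H_jh<H_1h$ wherever $H_jh>0$. Hence $\|H_j\|<\|H_1\|=1$ for $j\geq2$.

The kernel of $H_1^*H_1$ is strictly positive on $\{W>0\}\times\{W>0\}$ and zero elsewhere. By the Perron–Frobenius–Jentzsch theorem, its top eigenvalue $1$ is simple, with an eigenfunction $g$ that is positive on $\{W>0\}$. The function $f=H_1g$ is also positive there, and $H_1^*f=g$. So $N$ has the orthogonal basis

$$
f_1=fe^{-i\varphi},\quad f_2=g,\qquad\text{with}\qquad B^*f_1=g,\quad B^*f_2=-fe^{i\varphi}.
$$

**Step 2: $z\in E(W^t)$ if and only if $(z,t)=(0,0)$.** Put

$$
\bar u(k)=\exp\big(kz-\bar k\bar z+t\Omega(k)\big).
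$$

By (17), $z\in E(W^t)$ if and only if $F=BuB^*\bar uF$ for some $F\ne0$. This holds at $(0,0)$.

Conversely, given such an $F$, put $h=uB^*\bar uF$. Then

$$
\|F\|=\|Bh\|\le\|h\|=\|B^*\bar uF\|\le\|F\|.
$$

Equality holds throughout. Hence $\bar uF\in N$ and $B^*Bh=h$, and so $F=Bh\in N$ as well.

By Step 1, there is $r>0$ such that $\bar u(r\zeta)$ agrees on $|\zeta|=1$ with a rational function of $\zeta$. On that circle,

$$
\bar u(r\zeta)=\exp\big(rz\zeta-r\bar z\zeta^{-1}+r^3t(\zeta^3-\zeta^{-3})\big).
$$

The exponential of a nonconstant Laurent polynomial has an essential singularity, so it is not rational. Therefore $z=0$ and $t=0$.

**Step 3: the atom of $\mu_W$ at $0$ equals $\pi$.** Take $t=0$ and apply (9) to the family $-BuB^*\bar u$, with parameter $z$. We may take $Z=\Pi$, because $1-BB^*$ is self-adjoint. With $\omega=kz-\bar k\bar z$, we find

$$
L(z)=\Pi\,(B\omega B^*-\omega)\big|_N+O(|z|^2).
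$$

The matrix elements of the linear term are $\langle\omega B^*f_i,B^*f_j\rangle-\langle\omega f_i,f_j\rangle$. They vanish for $i=j$. For $(i,j)=(1,2)$ and $(2,1)$ they equal $-\gamma z$ and $\gamma\bar z$ respectively, where

$$
\gamma=2\int_{\mathbb C}|k|fg>0 .
$$

By (10) and (17), $|\tau_W(z)|\asymp|z|^2$ near $0$. Thus $\mu_W=|\Phi W|^2+\pi\delta_0$.

**Step 4: the solution.** For $(z,t)\ne(0,0)$ define

$$
U(z,t)=\Phi(W^t)(z),\qquad V=-\partial a_1,
$$

where $a_1$ is given by (15) in terms of the normalized solution $(a,\bar d)$ for $W^t$.

Since $W$ has compact support, $Wu$, $W\bar u$ and $T$ are real-analytic in $(x,y,t)$. By Step 2, $U$ and $V$ are real-analytic off the origin. The function $W$ satisfies (14). So by Proposition 8, $U$ is a real Schwartz solution of mass $m$ for $t\ne0$. By continuity, $U$ is real and (1) holds also for $t=0$, $z\ne0$.

Lemma 2 gives the rapid decay of $U(\cdot,0)$ and its derivatives. For every $t$, the function $a_1$ is bounded near infinity and satisfies $\bar\partial a_1=-U^2$ there. After being cut off near the origin, it is therefore a constant plus the Cauchy transform of a Schwartz function. Hence $V=O(|z|^{-2})$.

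Finally, Step 3 and (13) give $M(U(\cdot,0))=m-\pi$, and Lemma 10 gives assertion 3. ∎

## 6. Proof of Theorem 3

### The index

On $L^2(\mathbb C;\mathbb C^2)$ let

$$
D=\begin{pmatrix}0&\partial\\-\bar\partial&0\end{pmatrix},\qquad\Gamma=D|D|^{-1},\qquad K_U=|D|^{-1/2}\,U\,|D|^{-1/2},
$$

where $|D|=\frac12\sqrt{-\Delta}$ and $U$ is real. The operator $\Gamma$ is self-adjoint and unitary. The Sobolev embedding $\dot H^{1/2}\subset L^4$ gives $\|K_U\|\lesssim\|U\|_2$. By Rellich's theorem and approximation, $K_U$ is compact. So $\Gamma+K_U$ is a bounded self-adjoint Fredholm operator.

For $U\in\mathcal S$, the substitution $\psi=|D|^{-1/2}\phi$ identifies $\ker(\Gamma+K_U)$ with the $L^4$ solutions of $\psi=-D^{-1}(U\psi)$. The inverse map is $\phi=-\Gamma|D|^{-1/2}(U\psi)$. In components, the equation for $\psi$ is

$$
\psi_1=C(U\psi_2),\qquad\psi_2=-\bar C(U\psi_1).
$$

Therefore $\Gamma+K_U$ is invertible if and only if $0\notin E(U)$. In that case define

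$$
\operatorname{ind}U=\text{the spectral flow of }\ \Gamma+\lambda K_U,\quad 0\le\lambda\le1 .
$$

We use the following standard facts about norm-continuous paths of bounded self-adjoint Fredholm operators with invertible endpoints [13, 6].

- Spectral flow is additive under concatenation, is invariant under homotopies with fixed endpoints, and vanishes on paths of invertible operators.
- Suppose the path is $C^1$ and its derivative is positive definite on every nontrivial kernel along the path. Then the spectral flow is the sum of the dimensions of these kernels.

The operators $\Gamma+K_U$ form a convex set of Fredholm operators. By the first fact, $\operatorname{ind}$ is therefore locally constant in the $L^2$ norm on the set of real $U\in\mathcal S$ with $0\notin E(U)$, and this set is relatively open in that norm. Since $\mathcal R$ is open, $\mathcal O$ is open.

### Nonzero index forces blow-up

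Let $U_0\in\mathcal O$ and $s=\Phi U_0$. Let $(t_-,t_+)$ be the component of $\{t:s^t\in\mathcal R\}$ containing $0$.

Suppose $t_+=\infty$. By Lemma 1(c), there is $t_1>0$ with $\sup_z\|T_{s^{t_1},z}\|<1$. Then $\lambda s^{t_1}$ is regular for all $\lambda\in[0,1]$, and it satisfies (14). Follow the path $\Phi(s^t)$ from $t=0$ to $t=t_1$, and then the path $\Phi(\lambda s^{t_1})$ from $\lambda=1$ to $\lambda=0$. By Lemma 2 and Corollary 6, this is a continuous path of real regular potentials from $U_0$ to $0$. So $\operatorname{ind}U_0=0$, a contradiction.

Thus $t_+<\infty$, and in the same way $t_->-\infty$. Since $\mathcal R$ is open, the sets $E(s^{t_\pm})$ are nonempty. Lemma 10 and Proposition 5 give the stated concentration of mass for $U(t)=\Phi(s^t)$. In particular $\|U(t)\|_\infty\to\infty$ at both endpoints. By Lemma 9, this is the maximal Schwartz solution.

### Proof of assertion 1

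Let $U\in\mathcal S$ be real, and either radial or of mass less than $2\pi$. We claim that

$$
E(U)\subset\{0\}. \tag{18}
$$

In the first case, $E(U)$ is finite and rotation invariant. In the second, $E(U)=-E(U)$ has at most one element by (13). This proves (18).

By (17), $0\in E(\lambda W)$ if and only if $1/\lambda$ is a singular value of $B_W$. So the hypotheses of assertion 1 imply that $\lambda W$ is regular.

The path $\Gamma+\lambda'K_W$, $0\le\lambda'\le\lambda$, has a nontrivial kernel at $\lambda'=1/\|B_W\|$. On any kernel along this path, the derivative is the form

$$
\langle K_W\phi,\phi\rangle=\int W|\psi|^2,\qquad\psi=|D|^{-1/2}\phi .
$$

This form is positive definite, since $W\psi=0$ implies $\psi=-\lambda'D^{-1}(W\psi)=0$. Hence $\operatorname{ind}(\lambda W)>0$.

### Proof of assertion 2

Take $W$ from Lemma 11 with mass in $(\pi,m)$. For $\lambda>1$ close to $1$, we have $M(\lambda W)<m$, and $\lambda W\in\mathcal O$ by assertion 1. Let $\eta\ne0$ be a real radial bump function supported in an annulus disjoint from $\operatorname{supp}W$. Put

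$$
U_n=\lambda W+c_n\eta\cos(n|z|),
$$

with $c_n>0$ chosen so that $M(U_n)=m$.

The sequence $c_n$ is bounded, so multiplication by $U_n-\lambda W$ tends to zero in the weak operator topology. Since $1_{\operatorname{supp}\eta}|D|^{-1/2}$ is compact, $K_{U_n}\to K_{\lambda W}$ in norm. Thus for large $n$, $\Gamma+K_{U_n}$ is invertible and $\operatorname{ind}U_n=\operatorname{ind}(\lambda W)\ne0$. As $U_n$ is radial, (18) gives $U_n\in\mathcal O$.

If $m<2\pi$, the conditions $M(U)<2\pi$, $0\notin E(U)$ and $\operatorname{ind}U\ne0$ persist under small $L^2$ perturbations of $U_n$. By (18), they imply $U\in\mathcal O$. ∎

### The Gaussian

For $W=e^{-|z|^2}$ we have $M(\lambda W)=\pi\lambda^2/2$, so Theorem 2 applies for $0\leq\lambda\le\sqrt2$. For $h=e^{-5|z|^2/2}$,

$$
B_Wh=e^{-|z|^2/2}\,\frac{1-e^{-3|z|^2}}{3z},\qquad\frac{\|B_Wh\|^2}{\|h\|^2}=\frac59\log\frac{16}7>0.459>1.48^{-2}.
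$$

So assertion 1 applies to all $\lambda\ge1.48$ outside the discrete set of reciprocals of singular values of $B_W$.

## 7. The focusing Davey–Stewartson II equation

**Theorem 4.** *Theorems 1 and 2 hold for complex-valued solutions of*

$$
q_t=i\big(q_{zz}+q_{\bar z\bar z}+2(V+\bar V)q\big),\qquad V_{\bar z}=(|q|^2)_z, \tag{19}
$$

*with $|q|^2$ in place of $U^2$.*

*Proof.* Take $\Omega(k)=i(k^2+\bar k^2)$ and drop condition (14). Lemma 1(c) holds by van der Corput's lemma for the second derivative.

In Proposition 8, put $q(t)=\Phi(s^t)$ and take

$$
\theta=kz+ik^2t,\qquad P=i\partial^2-i\bar\partial^2+2iV,\qquad S=2iq_{\bar z}.
$$

As before, $V=-\partial a_1=\partial C|q|^2$, $d_1=-\bar q$ and $d_2=\partial\bar q-\bar qa_1$. With $\Lambda=\partial_t-i\partial^2+i\bar\partial^2-2ik\partial$, we have

$$
\chi_1=\Lambda a-2iVa-2iq_{\bar z}d,\qquad\chi_2=\Lambda d+2i\bar Vd-2i(\partial\bar q)a .
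$$

Both are $O(1/k)$, so both vanish. The coefficient of $k^{-1}$ in $\chi_2$ is

$$
-\bar q_t-i\big(\partial^2\bar q+\bar\partial^2\bar q+2(V+\bar V)\bar q\big),
$$

which gives (19).

Uniqueness follows from the $L^2$ estimate for the difference of two solutions, because $V+\bar V$ is real and $\|V-V'\|_2\lesssim\|q-q'\|_2$. In Step 2 of Section 5, the Laurent polynomial becomes $rz\zeta-r\bar z\zeta^{-1}+ir^2t(\zeta^2+\zeta^{-2})$, which again is constant only for $(z,t)=(0,0)$. The remaining arguments are unchanged. ∎
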